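\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A dimension-free extension theorem for quasiconformal mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
P.~Tukia and J.~V\"ais\"al\"a proved in 1982 that every $K$-quasiconformal homeomorphism of $\R^n$ extends to a $K^*$-quasiconformal homeomorphism of $\R^{n+1}$, where $K^*$ depends on $K$ and $n$.

We show that $K^*$ can be chosen independently of $n$, and that its optimal value tends to $K$ as $n\to\infty$. In high dimensions the extension is the barycentric one of Douady and Earle. We prove that it is a diffeomorphism whenever the linear dilatation is at most $1+c/\log n$, and that this order is sharp.

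For mappings of arbitrary linear dilatation $H$, we construct an extension to $\R^{2n+1}$ whose linear dilatation is bounded in terms of $H$ alone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Most constants in the theory of quasiconformal mappings of $\R^n$ depend on $n$, because they come from volume, modulus or compactness arguments. Anderson, Vamanamurthy and Vuorinen \cite{AVV} removed this dependence from the basic distortion theorems, and V\"ais\"al\"a \cite{V2} built a theory in Banach spaces in which the dimension plays no role. Recently Guo, Huang and Wang \cite{GHW} took up the same question for the Gehring--Hayman inequality of Heinonen and Rohde \cite{HR}. Bian and Cui \cite{BC} then obtained dimension-free distortion theorems in terms of the linear dilatation.

All these works concern estimates for a given mapping. The present paper is motivated by the dimension-free programme of \cite{GHW}, although it uses none of its results. We treat a central \emph{existence} theorem of the subject: extension to one dimension higher.

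Throughout, $n\ge2$, and quasiconformal homeomorphisms may reverse orientation. If $l(Df)$ is the least singular value of $Df$, the outer, inner and linear dilatations of $f$ are
\[
K_O(f)=\operatorname*{ess\,sup}\frac{\|Df\|^n}{|\det Df|},\quad
K_I(f)=\operatorname*{ess\,sup}\frac{|\det Df|}{l(Df)^n},\quad
H(f)=\operatorname*{ess\,sup}\frac{\|Df\|}{l(Df)}.
\]
As in \cite{V1}, $f$ is \emph{$K$-quasiconformal} if $K(f)=\max\{K_O(f),K_I(f)\}\le K$. We have
\begin{equation}\label{eq:HK}
H(f)^{n/2}\le K(f)\le H(f)^{n-1}.
\end{equation}

The extension problem begins with the work of Beurling and Ahlfors \cite{BA} on the line. It was solved by Ahlfors \cite{Ah} for $n=2$, by Carleson \cite{Ca} for $n=3$, and by Tukia and V\"ais\"al\"a in general.

\begin{ThmA}[\cite{TV}]
Every $K$-quasiconformal homeomorphism of $\R^n$ extends to a $K^*$-quasiconformal homeomorphism of $\R^{n+1}$, where $K^*$ depends only on $K$ and $n$.
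\end{ThmA}

Let $K^*(n,K)$ be the infimum of the admissible constants. The proof of Theorem A glues local approximations by Sullivan's deformation theory. It relies on compactness, and the number of gluing stages grows with $n$, so it says nothing about $K^*(n,K)$ as $n\to\infty$.

Explicit extensions are known in special cases. Kovalev and Onninen \cite{KO} treated $\delta$-monotone mappings, and Reimann \cite{Re} treated quasiconformal vector fields. Tukia \cite{Tu} constructed an equivariant extension for $K$ close to $1$, and the barycentric extension is also quasiconformal in that case \cite[Section 11]{DE}. There the required closeness to $1$ depends on $n$ in an unspecified way.

\subsection{Main results}
Our main result removes the dimension from Theorem A and determines the limit of the best constant.

\begin{thm}\label{thm:main}
For every $K\ge1$,
\[
\sup_{n\ge2}K^*(n,K)<\infty\qquad\text{and}\qquad\lim_{n\to\infty}K^*(n,K)=K.
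\]
More precisely, there is a constant $C_K$, depending only on $K$, such that for all $n\ge2$,
\[
K^{n/(n-1)}\le K^*(n,K)\le K+C_K\frac{\log n}{\sqrt n}.
\]
\end{thm}

Theorem A is used only for the finitely many dimensions below a threshold depending on $K$. Above the threshold we use the barycentric extension of Douady and Earle, which is recalled in Section \ref{sec:bary}. Let $\rho$ be the hyperbolic metric of curvature $-1$ in the unit ball $\B^{n+1}$.

\begin{thm}\label{thm:bary}
There are absolute constants $c,C>0$ with the following property. Let $1/n\le\eps\le c/\log n$, let $f$ be a quasiconformal homeomorphism of $\Sp^n$ with $H(f)\le e^\eps$, and put
\[
\kappa=C\big(\eps^{3/2}\log n+\eps^2\log^2n\big).
\]
Then the barycentric extension $F$ of $f$ is a real analytic diffeomorphism of $\B^{n+1}$. For all $x,y\in\B^{n+1}$,
\[
e^{-\kappa}K_I(f)^{-1/n}\rho(x,y)\le\rho(F(x),F(y))\le e^{\kappa}K_O(f)^{1/n}\rho(x,y),
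\]
and
\[
K_O(F)\le e^{n\kappa}K_O(f),\qquad K_I(F)\le e^{n\kappa}K_I(f).
\]
\end{thm}

In high dimensions, Theorem \ref{thm:bary} adds three things to Theorem A.
\begin{enumerate}
\item For bounded $K$, neither the outer nor the inner dilatation increases by more than $o(1)$.
\item The extension is analytic and commutes with M\"obius transformations. Hence, if $f$ conjugates two torsion-free Kleinian groups, the quotient manifolds are diffeomorphic by an $e^{\eps+\kappa}$-bi-Lipschitz map.
\item By \eqref{eq:HK}, the barycentric extension is a diffeomorphism for all $K\le\exp(cn/(2\log n))$, and not only for $K$ near $1$.
\end{enumerate}
The range $\eps\le c/\log n$ is optimal up to the value of $c$; see Example \ref{ex}.

Beyond this range we still obtain a dimension-free extension, at the cost of more dimensions.

\begin{thm}\label{thm:double}
For every $H\ge1$ there is $H^*$, depending only on $H$, such that every quasiconformal homeomorphism $f$ of $\R^n$ with $H(f)\le H$ extends to a quasiconformal homeomorphism $f^*$ of $\R^{2n+1}$ with $H(f^*)\le H^*$.
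\end{thm}

We do not know whether $2n+1$ can be replaced by $n+1$ in Theorem \ref{thm:double}. Example \ref{ex} shows that the barycentric extension cannot achieve this for any $H>1$.

\subsection{Outline of the proof}
By \eqref{eq:HK}, a $K$-quasiconformal map has $H-1=O(1/n)$ for fixed $K$, and its extension must satisfy the same bound. A perturbation argument is therefore useful only if it loses no unbounded factor in $H-1$, not even $\log n$.

Normalize $f$ to have mean value zero, as in Hersch's eigenvalue estimate \cite{He}. Its Dirichlet energy is then bounded below by the Poincar\'e inequality and above by the integral of the Jacobian, and the two bounds nearly agree. A related use of spherical harmonics appears in \cite{LZ}. We insert this information into the formula for the derivative of a barycentre map, in the manner of \cite{BCG}. This gives an almost sharp Lipschitz constant for $F$, and likewise for the extension $G$ of $f^{-1}$. Concentration of measure shows that $G\circ F$ is close to the identity.

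The harder part is to bound the derivative of $F$ from below. It is determined by increments of $f$ at scale $n^{-1/2}$. A dyadic argument in the spirit of John \cite{Jo} shows that these increments turn by $O(\eps)$ from one scale to the next. So $F$ is a diffeomorphism, with an error $\eps\log n$. We then remove the logarithm from the first order term. To do so we write the derivative at the origin as an average of difference quotients near the sphere, and bound these from below using the Lipschitz constant of $G$.

For Theorem \ref{thm:double} we compare the graphs of $F$ and $G$ in $\B^{n+1}\times\B^{n+1}$, as in Klee's trick \cite{Kl}. Gromov hyperbolicity provides a flow that carries the boundary of a tube about one graph onto the boundary of a tube about the other. The result resembles Gromov's homeomorphism between unit tangent bundles \cite{Gr}, but it is bi-Lipschitz and need not preserve geodesics.

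\smallskip
\textbf{Structure.} Section \ref{sec:pre} contains preliminaries and the example. Section \ref{sec:up} gives upper bounds for the barycentric extension, and Section \ref{sec:low} gives lower bounds. The main results are deduced in Section \ref{sec:main}. The proof of the lifting theorem needed for Theorem \ref{thm:double} is postponed to Section \ref{sec:lift}.

\smallskip
\textbf{Notations.} We write $\Sp=\Sp^n$ and $\B=\B^{n+1}$. The rotation invariant probability measure on $\Sp$ is $\sigma$. Unmarked integrals and the norms $\|\cdot\|_p$ refer to $\sigma$, and $\bar u=\int u$. For a unit vector $k$ we put $\xi_k=\ip{\xi}{k}$ and $f_k=\ip{f}{k}$. For $v\ne0$ we put $v^*=v/|v|^2$, so that $|v^*-w^*|=|v-w|/(|v||w|)$. The operator norm of a matrix $A$ is $\|A\|$, and its Hilbert--Schmidt norm is $|A|$.

In Sections \ref{sec:pre}--\ref{sec:main}, $C$ denotes absolute constants, and $O(t)$ is a number, vector or matrix of (operator) norm at most $Ct$.

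\section{Preliminaries}\label{sec:pre}

\subsection{Quasiconformal mappings of the sphere}
We use the following standard facts \cite[Sections 32--34]{V1}. A quasiconformal homeomorphism $f$ of $\Sp$ lies in $W^{1,n}$, and its differential is invertible almost everywhere. The function $\lambda=|\det Df|^{1/n}$ satisfies
\begin{equation}\label{eq:vol}
\int_E\lambda^n=\sigma(fE)\quad\text{for measurable }E\subset\Sp.
\end{equation}
In particular $\|\lambda\|_p\le1$ for $p\le n$. The dilatations are unchanged by composition with M\"obius transformations. Moreover $K_O(f^{-1})=K_I(f)$ and $H(f^{-1})=H(f)$.

\subsection{A moment inequality}
The first two positive eigenvalues of the Laplacian on $\Sp$ are $n$ and $2(n+1)$, and the first eigenspace consists of the linear functions. In particular we have the Poincar\'e inequality $n\|u-\bar u\|_2^2\le\|\nabla u\|_2^2$. Its $L^p$ version below is due to Aida and Stroock \cite{AS}.

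\begin{lem}\label{lem:mom}
If $p\ge2$ and $u\in W^{1,p}(\Sp)$, then $\|u-\bar u\|_p\le\sqrt{p/n}\,\|\nabla u\|_p$.
\end{lem}

\begin{proof}
We may assume that $u$ is smooth and $\bar u=0$. Apply the logarithmic Sobolev inequality $\operatorname{Ent}(v^2)\le\frac2n\int|\nabla v|^2$ of \cite{MW} to $v=|u|^{q/2}$, and then H\"older's inequality. For $2\le q\le p$ this gives
\[
\frac{d}{dq}\|u\|_q^2=\frac2{q^2}\|u\|_q^{2-q}\operatorname{Ent}(|u|^q)\le\frac1n\|\nabla u\|_q^2\le\frac1n\|\nabla u\|_p^2 .
\]
Integrate over $[2,p]$ and use the Poincar\'e inequality.
\end{proof}

\subsection{The barycentric extension}\label{sec:bary}
For $x,y\in\B$ we have $|x|=\tanh(\rho(0,x)/2)$ and
\begin{equation}\label{eq:sinh}
\sinh\frac{\rho(x,y)}2=\frac{|x-y|}{\sqrt{(1-|x|^2)(1-|y|^2)}}.
\end{equation}
Let $M_y$ be the hyperbolic translation along the diameter through $y$ that sends $y$ to $0$. Then $M_y^{-1}=M_{-y}$, $DM_y(y)=(1-|y|^2)^{-1}I$, and
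\begin{equation}\label{eq:M}
M_y(\zeta)=(1-|y|^2)(\zeta-y)^*-y\qquad(\zeta\in\Sp).
\end{equation}

Let $f$ be a homeomorphism of $\Sp$. For each $x\in\B$ there is a unique $F(x)\in\B$ with
\begin{equation}\label{eq:DE}
\int M_{F(x)}(f(\xi))\Big(\frac{1-|x|^2}{|\xi-x|^2}\Big)^n d\sigma(\xi)=0 .
\end{equation}
The map $F$, with $F=f$ on $\Sp$, is the \emph{barycentric extension} of $f$. It is continuous on $\overline\B$ and real analytic in $\B$. It is also \emph{natural}: if $M,M'$ are M\"obius transformations of $\B$, the extension of $MfM'$ is $MFM'$. See \cite[Section 11]{DE}. We always write $g=f^{-1}$, and $G$ for the barycentric extension of $g$.

We call $f$ \emph{centred} if $\int f=0$, that is, if $F(0)=0$. For any $f$ and $x\in\B$, the map $f^x=M_{F(x)}fM_x^{-1}$ is centred. Let $T_x$ be the derivative at $0$ of its extension. By naturality,
\begin{equation}\label{eq:Tx}
DF(x)=\Lambda(x)T_x,\qquad\text{where}\quad\Lambda(x)=\frac{1-|F(x)|^2}{1-|x|^2}.
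\end{equation}
Thus $T_x$ is the derivative of $F$ at $x$ measured in the hyperbolic metric. The extension of $(f^x)^{-1}$ sends $0$ to a point at distance $\rho(GF(x),x)$ from $0$. So it suffices to estimate $T_x$ and $\rho(GF(x),x)$ for centred maps at $x=0$.

For centred $f$ we put $T=T_0$ and
\[
Ah=(n+1)\int\xi_hf(\xi)\,d\sigma(\xi),\qquad Bh=h-\int\ip{f}{h}f,\qquad\mu=\max_{|k|=1}\int f_k^2 .
\]
The map $\xi\mapsto A\xi$ is the orthogonal projection of $f$ onto the linear maps. Bessel's inequality therefore gives
\begin{equation}\label{eq:bessel}
|A^{\mathsf T}k|^2\le(n+1)\int f_k^2\qquad(|k|=1).
\end{equation}

\begin{lem}\label{lem:form}
\textup{(1)} If $f$ is centred, then
\[
BT=\frac n{n+1}A\qquad\text{and}\qquad\|T\|\le\frac n{n+1}\cdot\frac{\sqrt{(n+1)\mu}}{1-\mu}.
\]
\textup{(2)} Let $f$ be any homeomorphism of $\Sp$, and suppose $F(0)=\tanh(d/2)k$ with $|k|=1$ and $d\in\R$. Then
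\[
\int\frac{f_k-\tanh d}{1-f_k\tanh d}=0 .
\]
\end{lem}

\begin{proof}
To first order in $y$, $M_y(\zeta)$ equals $\zeta-2y+2\ip{y}{\zeta}\zeta$. To first order in $x$, the kernel in \eqref{eq:DE} equals $1+2n\ip{x}{\xi}$. Differentiating \eqref{eq:DE} at $0$ gives the identity in (1). The inequality follows from \eqref{eq:bessel} and $B\ge(1-\mu)I$. Statement (2) is the $k$-component of \eqref{eq:DE} at $x=0$.
\end{proof}

\subsection{Sharpness of the range}
Extensions defined by averaging can fail to be injective in higher dimensions; compare \cite{La}. The next example shows how little dilatation is needed for this.

\begin{exam}\label{ex}
For all large $n$ there is a bi-Lipschitz homeomorphism $f$ of $\Sp$ with $H(f)\le1+C/\log n$ whose barycentric extension is not injective.
\end{exam}

\begin{proof}
Let $m=\lfloor n/2\rfloor$. Write $\xi=(u,s_1v_1,s_2v_2)\in\R\times\R^m\times\R^{n-m}$ with $|v_i|=1$ and $s_i\ge0$, and put $q(\xi)=(u,s_1,s_2)\in\Sp^2$. The metric of $\Sp$ is $|dq|^2+s_1^2|dv_1|^2+s_2^2|dv_2|^2$. Let $p=(0,2^{-1/2},2^{-1/2})$. We have $\int u^2=1/(n+1)$, and each $s_i^2$ has mean $\frac12+O(1/n)$ and variance $O(1/n)$. Hence
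\begin{equation}\label{eq:conc}
\int|q-p|^2\le C/n .
\end{equation}

Let $\vartheta(s)$ equal $\pi$ for $s\le n^{-1/8}$, equal $0$ for $s\ge n^{-1/16}$, and be affine in $\log s$ in between. Let $\phi\colon\Sp^2\to\Sp^2$ rotate the circle of radius $s$ about $p$ through the angle $\vartheta(s)$. Define $f$ by replacing $q$ with $\phi(q)$ and keeping $v_1,v_2$. Since $|s\vartheta'(s)|\le16\pi/\log n$, and $\phi$ changes $s_1,s_2$ by factors $1+O(n^{-1/16})$, the map $f$ is $(1+C/\log n)$-bi-Lipschitz.

Let $e=(1,0,0)$. As $f$ commutes with the orthogonal transformations of $\R^m$ and of $\R^{n-m}$, we have $F(te)=\chi(t)e$ for a continuous function $\chi$ with $\chi(\pm1)=\pm1$. Take $t=n^{-1/4}$ and $\tau=2t/(1+t^2)$. The map $M_{-te}$ moves points of $\Sp$ by $O(t)$, and the first coordinate of $M_{-te}(\xi)$ is $(u+\tau)/(1+\tau u)=\tau+O(|u|)$. By \eqref{eq:conc}, outside a set of measure $O(n^{-3/4})$ the point $q(M_{-te}(\xi))$ lies within $n^{-1/8}$ of $p$. There $f$ reverses the sign of the first coordinate. Therefore
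\[
\int\ip{f\circ M_{-te}}{e}=-\tau+O(n^{-1/2})<0 .
\]
The integral in Lemma \ref{lem:form}(2) is decreasing in $d$. Applying that lemma to $f\circ M_{-te}$, we get $\chi(t)<0$. In the same way $\chi(-t)>0$. So $\chi$ has at least three zeros.
\end{proof}

\section{Upper bounds for the barycentric extension}\label{sec:up}

\subsection{Arbitrary dilatation}
Lipschitz bounds for $F$ that depend on the dimension are known; see for instance \cite{PS}. The following bounds do not depend on it.

\begin{prop}\label{prop:large}
Let $H(f)\le H$ and $n\ge8H^4$. Then $F$ is $2H$-Lipschitz with respect to $\rho$, and $\rho(GF(x),x)\le144H^4+2$ for all $x\in\B$.
\end{prop}

\begin{proof}
We may assume that $f$ is centred and $x=0$. Since $\|Df\|\le H\lambda$, the Poincar\'e inequality gives $\mu\le H^2/n\le1/2$. So $\|T\|\le2H$ by Lemma \ref{lem:form}(1). The Poincar\'e inequality also gives
\[
n=n\int|f|^2\le\int|Df|^2\le nH^2\int\lambda^2 .
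\]

Write $G(0)=\tanh(d/2)k$ with $d\ge0$. Put $\beta(\xi)=\operatorname{artanh}\xi_k$ and $E=\{\beta\le1\}$. Chebyshev's inequality gives $\sigma(\Sp\setminus E)\le2/n$, so $\int_{\Sp\setminus E}\lambda^2\le\sqrt{2/n}\le1/(2H^2)$. By \eqref{eq:vol} and H\"older's inequality,
\[
\sigma(fE)^{2/n}\ge\int_E\lambda^2\ge\frac1{2H^2}.
\]

Let $\ell=144H^4$ and $u=\min\{1,(\beta-1)_+/\ell\}$. The coordinate $\xi_k$ has density $c_n(1-z^2)^{(n-2)/2}$ with $c_n\le\sqrt n$, and $|\nabla\beta|=(1-\xi_k^2)^{-1/2}$. Hence $\int|\nabla u|^n=c_n\ell^{1-n}$, and $\|\nabla u\|_n\le2\ell^{-1/2}$. The function $v=u\circ g$ vanishes on $fE$. Lemma \ref{lem:mom} and a change of variables give
\[
\frac{\bar v}{2H}\le\|v-\bar v\|_n\le\|\nabla v\|_n\le H\|\nabla u\|_n\le2H\ell^{-1/2}.
\]
Thus $\sigma\{\beta\circ g\ge\ell+1\}\le\bar v\le1/3$.

Lemma \ref{lem:form}(2), applied to $g$, says that $\int\tanh(\beta\circ g-d)=0$. If $d\ge\ell+2$, this integral would be at most $\frac13-\frac23\tanh1<0$. So $d<\ell+2$.
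\end{proof}

\subsection{Small dilatation}
The following assumptions are in force until the end of Section \ref{sec:low}.

\medskip
\noindent\textbf{Standing Assumptions.} \emph{We have $1/n\le\eps\le c/\log n$, where $c$ is a small absolute constant. The family $\F$ consists of all quasiconformal homeomorphisms of $\Sp$ with $H(f)\le e^\eps$.}
\medskip

Taking $c$ small forces $n$ to be large. The family $\F$ is closed under inversion and under composition with M\"obius transformations. For $f\in\F$ put
\[
a=\tfrac1n\log K_O(f),\qquad b=\tfrac1n\log K_I(f).
\]
Then $0\le a,b\le\eps$. The singular values of $Df$ have the form $\lambda e^{s_i}$ with $\sum s_i=0$ and $-b\le s_i\le a$.

\begin{lem}\label{lem:hersch}
Let $f\in\F$ be centred. Then
\begin{enumerate}
\item $\int\lambda^2$ and $|A|^2/(n+1)$ both lie in $[1-4\eps^2,1]$;
\item $(n+1)\mu\le e^{2a}(1+C\eps/n)$, and $\|T\|\le e^{a+C\eps/n}$.
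\end{enumerate}
Consequently, for every $f\in\F$, the map $F$ is $e^{a+C\eps/n}$-Lipschitz and $G$ is $e^{b+C\eps/n}$-Lipschitz with respect to $\rho$.
\end{lem}

\begin{proof}
(1) Write $f(\xi)=A\xi+f'(\xi)$, where $f'$ is a sum of spherical harmonics of degree at least $2$. Then $|A|^2/(n+1)+\|f'\|_2^2=1$. Since $\sum e^{2s_i}\le n(1+4\eps^2)$,
\[
n+(n+2)\|f'\|_2^2\le\int|Df|^2\le n(1+4\eps^2)\int\lambda^2\le n(1+4\eps^2).
\]
Both claims follow.

(2) By (1) and \eqref{eq:vol}, $\|1-\lambda^2\|_2^2\le8\eps^2$. Choose $k$ with $\int f_k^2=\mu$. As $f$ takes values in $\Sp$, we have $|\nabla f_k|^2\le e^{2a}\lambda^2(1-f_k^2)$. Lemma \ref{lem:mom} gives $\|f_k\|_4^2\le C/n$, and so
\[
\int\lambda^2f_k^2\ge\mu-\|1-\lambda^2\|_2\|f_k\|_4^2\ge\mu-C\eps/n .
\]
The Poincar\'e inequality now yields $n\mu\le e^{2a}(1-\mu+C\eps/n)$. Since $e^{2a}\ge1$, this proves the bound for $\mu$. In particular $1-\mu\ge n/(n+1)-C\eps/n$, and Lemma \ref{lem:form}(1) gives the bound for $\|T\|$.
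\end{proof}

We measure the failure of $G$ to invert $F$ by
\[
\eta=\sup\{\rho(GF(x),x):\ f\in\F,\ x\in\B\}.
\]
By symmetry, also $\rho(FG(y),y)\le\eta$ for all $y\in\B$.

\begin{lem}\label{lem:eta}
If $f\in\F$ is centred, then $\rho(0,G(0))\le5|\bar g|\le C(\eps+n^{-1/2})$. Hence $\eta\le C(\eps+n^{-1/2})$.
\end{lem}

\begin{proof}
Write $\bar g=|\bar g|k$ with $|k|=1$, and let $E=\{\xi_k\le0\}$. Lemma \ref{lem:hersch}(1) and H\"older's inequality on each hemisphere give
\[
1-4\eps^2\le2^{-1+2/n}\big(\sigma(fE)^{2/n}+1\big).
\]
So $\sigma(fE)^{2/n}\ge1-8\eps^2-3/n$. It follows that $\sigma(fE)\ge e^{-p}$, where $p=8n\eps^2+3\le n$. Since $g_k\le0$ on $fE$, Lemma \ref{lem:mom} gives
\[
e^{-1}|\bar g|\le\big\|g_k-|\bar g|\big\|_p\le e^\eps\sqrt{p/n}\le C(\eps+n^{-1/2}).
\]

Now write $G(0)=\tanh(d/2)h$ with $|h|=1$ and $d\ge0$, and put $\tau=\tanh d$. For $|z|\le1$,
\[
\frac{z-\tau}{1-\tau z}=z-\tau\frac{1-z^2}{1-\tau z}\le z-\frac\tau2(1-z^2).
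\]
By the Poincar\'e inequality, $\int g_h^2\le|\bar g|^2+e^{2\eps}/n\le1/2$. So Lemma \ref{lem:form}(2) gives $\tau\le4|\bar g|$. As $|\bar g|$ is small, $d\le5|\bar g|$.
\end{proof}

\section{Lower bounds for the barycentric extension}\label{sec:low}

We keep the Standing Assumptions and put
\[
\omega=\eps+\eta,\qquad\delta=\omega\log n .
\]
Then $1/n\le\eps\le\omega\le\delta$. By Lemma \ref{lem:eta}, $\delta$ is as small as we wish once $c$ is small. For centred $f\in\F$, let $\hat f\colon\R^{n+1}\to\R^{n+1}$ be the cone extension, given by $\hat f(t\xi)=tf(\xi)$ for $t\ge0$.

\subsection{Linearity at unit scale}

\begin{lem}\label{lem:unit}
Let $f\in\F$ be centred. For $x\in\overline\B$ and $u,v\in\R^{n+1}$,
\[
F(x)=\hat f(x)+O(\omega),\qquad\hat f(u+v)=\hat f(u)+\hat f(v)+O\big(\omega(|u|+|v|)\big).
\]
\end{lem}

\begin{proof}
Both $F$ and $G$ are $e^{2\eps}$-Lipschitz, and they are inverse to each other up to $\eta$. So
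\[
|\rho(F(x),F(y))-\rho(x,y)|\le C\omega(1+\rho(x,y)).
\]
Taking $y=0$ gives $|F(x)|=|x|+O(\omega)$ throughout $\B$. By \eqref{eq:sinh} and polarization,
\begin{equation}\label{eq:ip}
\ip{F(x)}{F(y)}=\ip{x}{y}+O(\omega)\qquad(|x|,|y|\le9/10).
\end{equation}
Every $z$ with $|z|=1/2$ is within $O(\omega)$ of $F(G(z))$, and $|G(z)|\le9/10$. Testing against all such $z$, we deduce from \eqref{eq:ip} that
\begin{equation}\label{eq:hom}
F(tx)=tF(x)+O(\omega)\qquad(|x|\le9/10,\ |t|\le1).
\end{equation}

Let $x=|x|\xi$ with $\rho(0,x)\ge1$. Divide $[0,x]$ by points $0=x_0,x_1,\dots,x_m=x$ into segments of equal hyperbolic length between $1$ and $2$, and put $p_j=F(x_j)$. These points are at mutual distance at least $1/2$. Applying \eqref{eq:hom} with $t=-1$ to $f^{x_j}$, we see that the broken geodesic $p_0p_1\cdots p_m$ turns by at most $C\omega$ at each interior vertex.

Let $\alpha_j$ be the angle at $p_j$ between $p_{j+1}$ and $p_m$, so that $\alpha_{m-1}=0$. For $j\le m-2$, the triangle $p_jp_{j+1}p_m$ has exterior angle $\alpha'\le\alpha_{j+1}+C\omega$ at $p_{j+1}$. Moreover
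\[
\tan(\alpha_j/2)\le e^{-\rho(p_j,p_{j+1})}\tan(\alpha'/2).
\]
Indeed, equality holds when $p_m$ is moved to infinity along the ray from $p_{j+1}$, and this only increases $\alpha_j$. Thus $\alpha_j\le\frac23\alpha'$ when $\alpha'$ is small. Downward induction gives $\alpha_0=O(\omega)$.

So the directions of $F(x)$ and $F(x_1)$ differ by $O(\omega)$. Together with \eqref{eq:hom}, this shows that $F(t\xi)=2tF(\xi/2)+O(\omega)$ for $0\le t<1$. By continuity the same holds for $t=1$, and the first assertion follows.

Now \eqref{eq:ip} gives $\ip{\hat f(u)}{f(\zeta)}=\ip{u}{\zeta}+O(\omega|u|)$ for all $\zeta\in\Sp$. As $f$ is onto, the second assertion follows.
\end{proof}

\subsection{Linearity at small scales}

\begin{lem}\label{lem:small}
Let $f\in\F$ be centred. If $\xi\in\Sp$, $x\in\overline\B$ and $|x-\xi|\ge n^{-2}$, then
\[
F(x)-f(\xi)=\hat f(x-\xi)+O(\delta|x-\xi|).
\]
\end{lem}

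\begin{proof}
After an orthogonal transformation of the target, $f(\xi)=\xi$. The inversion $J(x)=\xi+2(x-\xi)^*$ maps $\overline\B\setminus\{\xi\}$ onto the half-space $P=\{z:\ip{z}{\xi}\le0\}$, and $J(0)=-\xi$. Put $\Phi=JFJ\colon P\to P$.

Let $z\in P$ with $|z|\le2$, and put $v=z-\xi$, so that $1\le|v|\le3$. Lemma \ref{lem:unit} gives $F(Jz)-\xi=2\hat f(v)^*+O(\omega)$. Hence
\begin{equation}\label{eq:Phi}
\Phi(z)=\xi+\hat f(v)+O(\omega)=\hat f(z)+O(\omega)\qquad(z\in P,\ |z|\le2).
\end{equation}

For $R\ge1$, choose a similarity $S$ of $P$ with $S(\Phi(-R\xi))=-\xi$. By naturality, the map $z\mapsto S(\Phi(Rz))$ arises in the same way from another centred member of $\F$ that fixes $\xi$. So it satisfies the corresponding estimate \eqref{eq:Phi}. Fix a unit vector $z\in P$ and use that estimate at $0$, $z$ and $tz$. For $\Delta(R)=(\Phi(Rz)-\Phi(0))/R$ we obtain
\[
|\Delta(tR)-\Delta(R)|\le C\omega|\Delta(R)|\qquad(1\le t\le2).
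\]
Also $\Delta(1)=f(z)+O(\omega)$. After $O(\log n)$ steps we get $\Delta(R)=f(z)+O(\delta)$ for $1\le R\le2n^2$. Thus
\[
\Phi(y)=\hat f(y)+O\big(\delta(1+|y|)\big)\qquad(y\in P,\ |y|\le2n^2).
\]

Take $y=J(x)$. Then $\max\{1,|y|\}\le|y-\xi|\le2n^2$, and Lemma \ref{lem:unit} gives
\[
\Phi(y)-\xi=\hat f(y-\xi)+O(\delta|y-\xi|).
\]
To finish, apply the map $v\mapsto2v^*$, which commutes with $\hat f$.
\end{proof}

\begin{lem}\label{lem:T}
Let $f\in\F$ be centred. Then $T=A+O(\delta/n)$, and $Th=f(h)+O(\delta)$ for every $h\in\Sp$. Moreover $\log|\det T|=O(n\delta^2)$.
\end{lem}

\begin{proof}
Let $\xi'=\xi-2\xi_hh$ be the reflection of $\xi$ in $h^\perp$. Then
\[
Ah=\frac{n+1}2\int\xi_h\big(f(\xi)-f(\xi')\big)\,d\sigma(\xi).
\]
If $|\xi_h|\ge n^{-2}$, Lemmas \ref{lem:unit} and \ref{lem:small} give $f(\xi)-f(\xi')=2\xi_hf(h)+O(\delta|\xi_h|)$. The remaining $\xi$ cause an error $O(1/n)$. Since $\int\xi_h^2=1/(n+1)$, we get $Ah=f(h)+O(\delta)$. In particular, all singular values of $A$ are $1+O(\delta)$.

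By \eqref{eq:bessel} and Lemma \ref{lem:hersch}(2), $(n+1)\int f_k^2=1+O(\delta)$ for every unit vector $k$. So $B=\frac n{n+1}I+O(\delta/n)$, and Lemma \ref{lem:form}(1) gives $T=A+O(\delta/n)$.

Write the singular values of $T$ as $e^{t_i}$, with $t_i=O(\delta)$. By Lemma \ref{lem:hersch}(1), the mean of the numbers $e^{2t_i}$ is $1+O(\eps^2+\delta/n)=1+O(\delta^2)$. Hence the mean of the $t_i$ is $O(\delta^2)$.
\end{proof}

We call a centred map \emph{normalized} if $T$ is symmetric and positive definite. By polar decomposition, every centred $f\in\F$ becomes normalized after an orthogonal transformation of the target. If $f$ is normalized, Lemma \ref{lem:T} gives $T=I+O(\delta)$ and $f=\id+O(\delta)$. By Lemmas \ref{lem:unit} and \ref{lem:small}, the displacement $W=F-\id$ then satisfies
\begin{equation}\label{eq:W}
|W(x)|\le C\delta,\qquad|W(x)-W(\xi)|\le C\delta|x-\xi|
\end{equation}
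whenever $x\in\overline\B$, $\xi\in\Sp$ and $|x-\xi|\ge n^{-2}$. This allows us to improve Lemma \ref{lem:eta} to a quadratic estimate.

\begin{lem}\label{lem:quad}
We have $\eta\le C\delta^2$ and $\delta\le C\eps\log n$.
\end{lem}

\begin{proof}
Let $f\in\F$ be normalized. For all $\xi,\zeta\in\Sp$ we have
\[
|W(\xi)-W(\zeta)|\le C\delta(|\xi-\zeta|+n^{-2}).
\]
For close points this follows from \eqref{eq:W} by comparing both with a third point at distance $2n^{-2}$ from $\xi$. Since $|g(\xi)-\xi|\le C\delta$,
\[
g(\xi)=\xi-W(g(\xi))=\xi-W(\xi)+O(\delta^2).
\]
Both $\xi$ and $W(\xi)$ have mean zero, so $|\bar g|\le C\delta^2$. By Lemma \ref{lem:eta}, $\eta\le C\delta^2$.

If $\eps\ge n^{-1/2}$, Lemma \ref{lem:eta} already gives $\omega\le C\eps$. Otherwise it gives $\omega\le Cn^{-1/2}$. Then $\eta\le C\omega^2\log^2n\le\omega/2$, and so $\omega\le2\eps$.
\end{proof}

\subsection{The sharp lower bound}

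\begin{lem}\label{lem:DF}
If $f\in\F$ is normalized and $|x|\le1-\frac1{2n}$, then $\Lambda(x)=1+O(\delta)$ and $DF(x)=I+O(\delta)$.
\end{lem}

\begin{proof}
By \eqref{eq:W}, $F(x)=x+O(\delta)$, and for every $\zeta\in\Sp$,
\[
f(\zeta)-F(x)=\zeta-x+O(\delta|\zeta-x|).
\]
Minimizing the norm over $\zeta$ gives $1-|F(x)|=(1+O(\delta))(1-|x|)$. So $\Lambda(x)=1+O(\delta)$. Since $1-|x|^2\le2|\zeta-x|$, formula \eqref{eq:M} now gives $M_{F(x)}(f(\zeta))=M_x(\zeta)+O(\delta)$. That is, $f^x=\id+O(\delta)$. Lemma \ref{lem:T}, applied to $f^x$, shows that $T_x=I+O(\delta)$. Now use \eqref{eq:Tx}.
\end{proof}

\begin{prop}\label{prop:low}
For every $f\in\F$ and $x\in\B$,
\[
l(T_x)\ge1-b-C\big(\delta^2+\delta\sqrt\eps\big).
\]
\end{prop}

\begin{proof}
We may assume that $f$ is normalized. It suffices to bound $\ip{Th}{h}$ from below for a unit vector $h$. Let $r=1-1/n$, and let $\nu$ be normalized Lebesgue measure on $r\B$.

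\smallskip
\noindent\textbf{Step 1: mean value formulas.} By Lemmas \ref{lem:unit} and \ref{lem:small}, $F(r\xi)=rf(\xi)+O(\delta/n)$. For a unit vector $k$ we have $\int|\xi_k|\le n^{-1/2}$. So the divergence theorem gives
\[
\int DF(x)k\,d\nu(x)=\frac{n+1}r\int\xi_kF(r\xi)\,d\sigma(\xi)=Ak+O(\delta/\sqrt n).
\]
By Lemma \ref{lem:T},
\begin{equation}\label{eq:mean}
\int DW\,d\nu=T-I+O(\delta/\sqrt n).
\end{equation}

If $Q=I+O(\delta)$, then $\operatorname{tr}(Q-I)=\log\det Q+O(n\delta^2)$. Apply this to $T$ and to $DF(x)=\Lambda(x)T_x$, and use the determinant estimate of Lemma \ref{lem:T}. For $x\in r\B$ we get
\[
\operatorname{tr}(T-I)=O(n\delta^2),\qquad\operatorname{tr}DW(x)=(n+1)\log\Lambda(x)+O(n\delta^2).
\]
Taking traces in \eqref{eq:mean} now yields
\begin{equation}\label{eq:logL}
\int\log\Lambda\,d\nu=O(\delta^2+\delta/\sqrt n).
\end{equation}

\smallskip
\noindent\textbf{Step 2: difference quotients.} Fix $0<\theta\le1/2$ and put $s=\theta/n$. For $x\in r\B$ let
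\[
y=x+sh,\qquad d=\rho(x,y),\qquad d'=\rho(F(x),F(y)).
\]
Lemma \ref{lem:DF} applies on the segment $[x,y]$. By \eqref{eq:sinh},
\[
\frac{|F(y)-F(x)|}{s}=\sqrt{\Lambda(x)\Lambda(y)}\;\frac{\sinh(d'/2)}{\sinh(d/2)}.
\]
The left side and the square root are both $1+O(\delta)$, and hence so is the last factor. Expanding to first order,
\begin{equation}\label{eq:dq}
\frac{\ip{W(y)-W(x)}{h}}s=\frac{\log\Lambda(x)+\log\Lambda(y)}2+\frac{\sinh(d'/2)}{\sinh(d/2)}-1+O(\delta^2).
\end{equation}

By \eqref{eq:sinh}, $d\le3\theta$ and $1/d\le C(1-|x|^2)/s$. Since $\int(1-|x|^2)\,d\nu\le4/n$,
\begin{equation}\label{eq:1d}
\int d^{-1}\,d\nu\le C/\theta .
\end{equation}
The Lipschitz bound for $G$ in Lemma \ref{lem:hersch} gives $d\le2\eta+e^{b+C\eps/n}d'$. So $(d-d')/d\le b+C\eps/n+2\eta/d$. The function $\sinh$ is convex on $[0,\infty)$, and $\frac d2\coth\frac d2\le1+d^2$. Therefore
\begin{equation}\label{eq:ratio}
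\frac{\sinh(d'/2)}{\sinh(d/2)}-1\ge-\frac{d-d'}2\coth\frac d2\ge-b-C\Big(\frac\eps n+\eps\theta^2+\frac\eta d\Big).
\end{equation}

\smallskip
\noindent\textbf{Step 3: integration.} The ratio of the volumes of the unit balls of $\R^n$ and $\R^{n+1}$ is at most $\sqrt n$. So a translation by at most $1/n$ changes $\nu$ by $O(n^{-1/2})$ in total variation. On the ball of radius $1-\frac1{2n}$, both $DW$ and $\log\Lambda$ are $O(\delta)$.

The left side of \eqref{eq:dq} is the average of $\ip{DW(x+th)h}{h}$ over $0\le t\le s$. By \eqref{eq:mean}, its $\nu$-integral is therefore $\ip{Th}{h}-1+O(\delta/\sqrt n)$. Likewise, \eqref{eq:logL} remains true with $\Lambda(y)$ in place of $\Lambda(x)$. Integrate \eqref{eq:dq}, and use \eqref{eq:1d}, \eqref{eq:ratio} and $\eta\le C\delta^2$. We obtain
\[
\ip{Th}{h}\ge1-b-C\Big(\frac{\delta^2}\theta+\eps\theta^2+\frac\delta{\sqrt n}\Big).
\]
Finally choose $\theta=\min\{1/2,\delta/\sqrt\eps\}$, and recall that $1/n\le\eps$.
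\end{proof}

\section{Proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:bary}]
Put $\kappa_0=\eps^{3/2}\log n+\eps^2\log^2n$. By Lemma \ref{lem:quad}, $\delta^2+\delta\sqrt\eps\le C\kappa_0$. Lemmas \ref{lem:hersch} and \ref{lem:T} and Proposition \ref{prop:low} show that for all $x\in\B$,
\[
e^{-b-C\kappa_0}\le l(T_x)\le\|T_x\|\le e^{a+C\kappa_0},\qquad\big|\log|\det T_x|\big|\le Cn\kappa_0 .
\]
Thus $F$ is a local diffeomorphism whose derivative is bounded below in the complete metric $\rho$. It is therefore a covering map, and hence a diffeomorphism of $\B$. The bi-Lipschitz bounds follow by integration along geodesics. By \eqref{eq:Tx},
\[
\log K_O(F)\le(n+1)a+Cn\kappa_0,\qquad\log K_I(F)\le(n+1)b+Cn\kappa_0 .
\]
Since $a,b\le\eps\le n\kappa_0$, the dilatation bounds follow as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ be a $K$-quasiconformal homeomorphism of $\R^n$. Put $f(\infty)=\infty$, and identify the upper half-space with $\B$ by a M\"obius transformation. By \eqref{eq:HK}, $H(f)\le e^\eps$ with $\eps=(1+2\log K)/n$. So Theorem \ref{thm:bary} applies for $n\ge n_0(K)$, and then $n\kappa\le C_Kn^{-1/2}\log n$.

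Extend $F$ to the lower half-space by reflection. The result is a homeomorphism of $\R^{n+1}$. A hyperplane is removable \cite[Theorem 35.1]{V1}, so this homeomorphism is $e^{n\kappa}K$-quasiconformal. This proves the upper bound for $n\ge n_0(K)$. By Theorem A, it holds in the remaining dimensions after increasing $C_K$.

For the lower bound, take $f(x)=|x|^{\alpha-1}x$ with $\alpha=K^{-1/(n-1)}$, so that $K(f)=K$. A $K'$-quasiconformal map of $\R^{n+1}$ is locally H\"older continuous with exponent $K'^{-1/n}$; see \cite[Section 18]{V1}. If it extends $f$, then $K'^{-1/n}\le\alpha$, that is, $K'\ge K^{n/(n-1)}$.
\end{proof}

Theorem \ref{thm:double} rests on the following lifting theorem, which is proved in Section \ref{sec:lift}. Here $X$ is hyperbolic space of dimension $n+1$, and $X\times\Sp$ carries the product metric.

\begin{thm}\label{thm:lift}
Let $L\ge1$, and let $F,G\colon X\to X$ be smooth $L$-Lipschitz maps such that $GF$ and $FG$ move each point by at most $L$. Then there is an $L'$-bi-Lipschitz diffeomorphism $\Theta=(\Theta_1,\Theta_2)$ of $X\times\Sp$ such that $\rho(\Theta_1(x,v),F(x))\le L'$ for all $(x,v)$. The constant $L'$ depends only on $L$.
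\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:double}]
For the finitely many $n<8H^4$, apply Theorem A $n+1$ times and use \eqref{eq:HK}.

Let $n\ge8H^4$, and realize $X$ as the upper half-space over $\R^n$. Apply Proposition \ref{prop:large} to $f$ and to $f^{-1}$. It shows that their barycentric extensions satisfy the hypotheses of Theorem \ref{thm:lift} with $L=144H^4+2$.

The map $((x',t),v)\mapsto(x',tv)$ is a conformal diffeomorphism of $X\times\Sp$ onto $\R^{2n+1}\setminus\R^n$. So $\Theta$ defines a diffeomorphism $f^*$ of $\R^{2n+1}\setminus\R^n$ with linear dilatation at most $L'^2$. Since $\Theta_1$ stays within bounded hyperbolic distance of $F$, the map $f^*$ extends continuously by $f$ on $\R^n$. The extended map is a continuous bijection of $\R^{2n+1}$, and hence a homeomorphism. By \cite[Theorem 35.1]{V1} it is quasiconformal, and $H(f^*)\le L'^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:lift}}\label{sec:lift}

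In this section, constants may depend on $L$ but not on $n$. We use the stability of quasigeodesics \cite[Theorem III.H.1.7]{BH}: a quasigeodesic in a Gromov hyperbolic space lies within bounded distance of the geodesic with the same end points. The bound depends only on the quasigeodesic constants and on the hyperbolicity constant. For $X$ the latter is absolute, since every triangle lies in a hyperbolic plane.

\subsection{Two vector fields}
On $X\times X$ put
\[
r_1(x,y)=\rho(y,F(x)),\qquad r_2(x,y)=\rho(x,G(y)).
\]
These functions are $(L+1)$-Lipschitz. The hypotheses give
\begin{equation}\label{eq:r}
r_1\le Lr_2+L,\qquad r_2\le Lr_1+L,\qquad\rho(F(x),F(x'))\ge\rho(x,x')/L-2 .
\end{equation}
Where $r_1,r_2>0$, define two vector fields. The field $U$ fixes $x$ and moves $y$ towards $F(x)$ at unit speed. The field $V$ fixes $y$ and moves $x$ towards $G(y)$ at unit speed. Then $Ur_1=Vr_2=-1$.

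The field $V$ may increase $r_1$ for a short time. The next lemma shows that, over a longer time, every mixture of $U$ and $V$ decreases it.

\begin{lem}\label{lem:flow}
There are $t_0\ge1$ and $R\ge4L$, depending only on $L$, with the following property. Let $z\colon[0,t_0]\to X\times X$ satisfy $\dot z=\chi U+(1-\chi)V$, where $\chi\colon[0,t_0]\to[0,1]$ is continuous. If $r_1(z(0))\ge R$, then $r_1(z(t_0))\le r_1(z(0))-1$.
\end{lem}

\begin{proof}
Write $z(t)=(x_t,y_t)$ and $\alpha=\int_0^{t_0}\chi\,dt$. Throughout, $R$ is taken large in terms of $t_0$ and $L$, while the constants $C$ do not depend on $t_0$.

We have $\rho(F(x_t),F(x_0))\le Lt_0$ and $\rho(y_t,F(x_0))\ge R-t_0$. So the angle at $y_t$ between $F(x_t)$ and $F(x_0)$ has cosine at least $1-1/t_0$. It follows that
\[
\rho(y_{t_0},F(x_0))\le\rho(y_0,F(x_0))-\alpha+1,\qquad\rho(y_0,y_{t_0})\le\alpha .
\]
By hyperbolicity, $y_{t_0}$ is within $C$ of the point $y'\in[y_0,F(x_0)]$ at distance $\alpha$ from $y_0$. By \eqref{eq:r}, $r_2(z(0))$ is also large. So the same argument shows that $x_{t_0}$ is within $C$ of the point $x'\in[x_0,G(y_0)]$ at distance $t_0-\alpha$ from $x_0$.

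The image of $[x_0,G(y_0)]$ under $F$ is a quasigeodesic from $F(x_0)$ to a point within $L$ of $y_0$. Hence $F(x')$, and with it $F(x_{t_0})$, is within $C$ of a point $y''\in[y_0,F(x_0)]$. By \eqref{eq:r},
\[
(t_0-\alpha)/L-C\le\rho(y'',F(x_0))\le Lt_0+C .
\]
As $R$ is large, the points $y_0,y',y'',F(x_0)$ lie on the geodesic in this order. Therefore
\begin{align*}
r_1(z(t_0))&\le\rho(y',y'')+C\\
&\le r_1(z(0))-\alpha-(t_0-\alpha)/L+C_1\le r_1(z(0))-t_0/L+C_1,
\end{align*}
where $C_1$ depends only on $L$. Choose $t_0=L(C_1+1)$, and then $R$.
\end{proof}

\subsection{Final proof of Theorem \ref{thm:lift}}
Let $R'=L(R+4)$, and put
\[
\Sigma_1=\{r_1=R\},\qquad\Sigma_2=\{r_2=R'\},\qquad N=\{r_1\ge R,\ r_2\le R'\}.
\]
By \eqref{eq:r}, $r_2<R'$ on $\Sigma_1$ and $r_1\ge R+3$ on $\Sigma_2$. So $N$ is a closed region whose boundary is the disjoint union of the hypersurfaces $\Sigma_1$ and $\Sigma_2$.

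Choose a smooth function $\chi\colon\R\to[0,1]$ with $|\chi'|\le2$ that equals $1$ on $(-\infty,R+1]$ and $0$ on $[R+2,\infty)$. On the set $\{r_1>R-1\}$, where $r_1,r_2\ge1$, define
\[
Z=\chi(r_1)U+(1-\chi(r_1))V .
\]
Then $|Z|\le1$. Where $\rho\ge1$, the Hessian of $\rho\colon X\times X\to\R$ has operator norm bounded by an absolute constant. Since $F$ and $G$ are $L$-Lipschitz, we get $\|\nabla Z\|\le C$.

On $N$ we have $r_1\le LR'+L$. By Lemma \ref{lem:flow}, no trajectory of $Z$ stays in $N$ for a time longer than $t_1=t_0(LR'+L)$. Near $\Sigma_1$ we have $Zr_1=-1$, and near $\Sigma_2$ we have $Zr_2=-1$. So every trajectory in $N$ enters through $\Sigma_2$ and leaves through $\Sigma_1$, transversally. Following trajectories backwards defines a diffeomorphism $\Psi\colon\Sigma_1\to\Sigma_2$, which moves points by at most $t_1$.

By Gr\"onwall's inequality, the differential of the flow has norm at most $e^{Ct_1}$ for times up to $t_1$ in either direction. Since $Zr_i=-1$ on $\Sigma_i$, the differentials of the two hitting times have norm at most $(L+1)e^{Ct_1}$. Hence $\|D\Psi\|\le C$ and $\|D\Psi^{-1}\|\le C$.

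It remains to identify $\Sigma_1$ and $\Sigma_2$ with $X\times\Sp$. We use the half-space model. For $p=(p',p_{n+1})\in X$, the isometry $\gamma_p(w)=(p',0)+p_{n+1}w$ sends $e_{n+1}$ to $p$. Let $S_R$ be the hyperbolic sphere of radius $R$ about $e_{n+1}$. It is a round sphere of radius $\sinh R$, and we identify it with $\Sp$ by scaling. For $w\in S_R$, the map $p\mapsto\gamma_p(w)$ is Lipschitz in $\rho$ with constant $(1+|w|)/w_{n+1}\le C$. Therefore
\[
\iota_1\colon X\times S_R\to\Sigma_1,\qquad\iota_1(x,w)=\big(x,\gamma_{F(x)}(w)\big),
\]
is a $C$-bi-Lipschitz diffeomorphism for the induced Riemannian metric on $\Sigma_1$. The same holds for
\[
\iota_2\colon X\times S_{R'}\to\Sigma_2,\qquad\iota_2(y,w)=\big(\gamma_{G(y)}(w),y\big).
\]
Put $\Theta=\iota_2^{-1}\circ\Psi\circ\iota_1$. This is a $C$-bi-Lipschitz diffeomorphism of $X\times\Sp$, and $\rho(\Theta_1(x,v),F(x))\le R+t_1$. \qed

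\end{document}
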